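\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{{\bf Theorem}}[section]
\newtheorem{lem}[thm]{{\bf Lemma}}
\newtheorem{cor}[thm]{{\bf Corollary}}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Entropy vs inverse entropy for free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Handel and Mosher proved that the ratio between the entropy of a fully irreducible automorphism of a free group of rank $N$ and that of its inverse is bounded by a constant $C_N$. We determine the order of growth of the best constant: $2N-2\le C_N\le 3N-4$ for all $N\ge3$. The upper bound comes from comparing entropy with a volume that is symmetric under inversion. It holds for every outer automorphism, and it has a version for all virtually compact special groups. The lower bound comes from explicit families built from high powers of twists.
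\end{abstract}

\maketitle

\section{Introduction}

Let $F_N$ be the free group with basis $x_1,\dots,x_N$, where $N\ge2$, and $\Out(F_N)$ its outer automorphism group. An element $\phi$ is {\it fully irreducible} if no positive power of it preserves the conjugacy class of a nontrivial proper free factor. By the work of Bestvina and Handel \cite{BH}, such an element resembles a pseudo-Anosov mapping class, and in particular has a stretch factor $\lambda(\phi)>1$. Two numbers are then attached to $\phi$, the entropy $\ent(\phi)=\log\lambda(\phi)$ and the entropy $\ent(\phi^{-1})$ of the inverse. For a pseudo-Anosov map they coincide, but for free groups they need not. We put
\[
C_N=\sup\Big\{\frac{\ent(\phi^{-1})}{\ent(\phi)}\ \Big|\ \phi\in\Out(F_N)\ \mbox{is fully irreducible}\Big\}.
\]
Since $\Out(F_2)$ is realized on a punctured torus, $C_2=1$.

Handel and Mosher \cite{HM} proved that $C_N$ is finite, which raises the problem of how it depends on $N$. Algom-Kfir and Bestvina \cite{AB} gave a second proof of finiteness. Their constant involves all mod $2$ homology classes in all double covers, and so is exponential in $N$. Dowdall, Kapovich and Leininger \cite{DKL} showed that $C_N$ is unbounded, by examples whose ratio grows logarithmically. For norms in place of stretch factors, Ladra, Silva and Ventura \cite{LSV} found outer automorphisms of norm about $n$ whose inverses have norm about $n^{N-1}$, as linear algebra suggests, and deduced a polynomial upper bound from \cite{AB}. These are the best bounds we know of.

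Our approach resembles that of Kin, Kojima and Takasawa \cite{KKT}. They compare the entropy of a pseudo-Anosov map with the volume of its mapping torus through inequalities
\begin{equation}\label{eq:KKT}
C^{-1}\,\vol(\phi)\le \ent(\phi)\le C\,\vol(\phi),
\end{equation}
valid under a bounded geometry condition. They also drive the two invariants apart by inserting high powers of a twist and counting without cancellation. The volume does not change when $\phi$ is inverted, so an inequality like (\ref{eq:KKT}) controls $\ent(\phi^{-1})/\ent(\phi)$. Clay \cite{Clay} pointed out this use for free groups, with $\ell^2$-torsion as the volume. We use a different volume, defined by the algebra of trace functions, for which no bounded geometry condition is needed.

Our aim is to show that $C_N$ grows linearly:
\begin{equation}\label{eq:main}
2N-2\le C_N\le 3N-4\qquad(N\ge3).
\end{equation}
In detail, let $L(\phi)$ be the largest factor by which $\phi$ stretches a cyclic word. We prove in {\bf Theorem \ref{thm:upper}} that
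\[
L(\phi^{-1})\le K\,L(\phi)^{3N-4}
\]
for every $\phi\in\Out(F_N)$, where $K$ depends only on $N$. In {\bf Theorem \ref{thm:lower}} we construct fully irreducible elements $\phi_n$ with $\lambda(\phi_n)=O(n)$ and $\lambda(\phi_n^{-1})\ge c\,n^{2N-2}$. Thus the exponent $N-1$ of linear algebra is wrong for free groups by a factor of at least two. The same bounds hold for the asymmetry of the thick part of Outer space ({\bf Corollary \ref{cor:outer}}). We also extend the Handel--Mosher inequality to all virtually compact special groups, such as right-angled Artin groups, in {\bf Theorem \ref{thm:special}}. We do not determine the exact value of $C_N$ for any $N\ge3$.

Some ingredients have well-known models. Hadari \cite{Hadari} identified stretch factors with growth rates of degrees on character varieties. The count behind our upper bound is an elementary form of B\'ezout's inequality, in the spirit of the bound $\deg f^{-1}\le(\deg f)^{d-1}$ for polynomial automorphisms of $\C^d$ \cite{BCW}. The use of Galois groups to certify full irreducibility is taken from Rivin \cite{Rivin}.

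Section 2 collects preliminaries. Section 3 defines the volume and proves the upper bounds. We introduce the examples in Section 4, and estimate their entropy in Section 5.

\section{Preliminaries}

\subsection{Entropy of outer automorphisms}

For $w\in F_N$, let $|w|$ be its word length and $\|w\|$ its cyclically reduced length. For $\alpha\in\Aut(F_N)$ put $|\alpha|=\max_i|\alpha(x_i)|$. For $\phi\in\Out(F_N)$ we define
\[
L(\phi)=\sup_{w\ne1}\frac{\|\phi(w)\|}{\|w\|},\qquad
\lambda(\phi)=\lim_{k\to\infty}L(\phi^k)^{1/k},\qquad
\ent(\phi)=\log\lambda(\phi).
\]
The limit exists because $L$ is submultiplicative, and $1\le\lambda(\phi)\le L(\phi)\le|\alpha|$ for every representative $\alpha$ of $\phi$. If $\phi$ is fully irreducible, then $\lambda(\phi)>1$ is the Perron--Frobenius eigenvalue of a train track representative \cite{BH}.

\subsection{Bounded cancellation}

An automorphism $\alpha$ induces a map $f$ of the Cayley tree to itself, sending a vertex $g$ to $\alpha(g)$. Put $b=N|\alpha|$. The bounded cancellation lemma (\cite{Cooper}, \cite[Lemma 3.1]{BFH}) says that $f$ sends each geodesic, finite or infinite, into the $b$-neighborhood of the geodesic joining the images of its ends. We use it in the following form. Conjugacy classes are regarded as reduced cyclic words.

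\begin{lem}\label{lem:BCC}
Suppose that $v$ and $\alpha(v)$ are nontrivial and cyclically reduced. Let $h$ and $r$ be integers with $h\ge 2N|\alpha|/|\alpha(v)|$ and $r>2h$. If a cyclic word $w$ contains $k$ disjoint subwords $v^{\pm r}$, then the cyclic word $\alpha(w)$ contains $k$ disjoint subwords $\alpha(v)^{\pm(r-2h)}$.
\end{lem}

\begin{proof}
Lift the subwords to the axis of $w$. For a vertex $p$ of this axis, let $\bar p$ be the projection of $f(p)$ to the axis of $\alpha(w)$. Identify both oriented axes with $\mathbb R$. Then $f(p)$ is within $b$ of $\bar p$, and $p\le q$ implies $\bar q\ge\bar p-b$.

If $[p,q]$ reads $v^{\pm r}$, then $[f(p),f(q)]$ reads $\alpha(v)^{\pm r}$ and has length greater than $4b$. Hence $\bar p<\bar q$. Removing $h$ periods from each end removes at least $2b$ letters there, so the remainder lies in $[\bar p+b,\bar q-b]$. These intervals are disjoint for distinct lifted subwords, and the construction is equivariant.
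\end{proof}

\subsection{Trace functions}

For $w\in F_N$, let $\chi_w$ be the function $\rho\mapsto\mathrm{tr}\,\rho(w)$ on $\mathrm{Hom}(F_N,\mathrm{SL}_2(\C))=\mathrm{SL}_2(\C)^N$. The $\C$-algebra $\T$ generated by these functions is a domain. The group $\Out(F_N)$ acts on it by algebra automorphisms, with $\phi(\chi_w)=\chi_{\phi(w)}$. Irreducible representations have $3$-dimensional conjugacy classes, and traces separate these classes. So $\T$ has transcendence degree
\[
d=3N-3,
\]
see \cite{Magnus}. We fix $w_1,\dots,w_d\in F_N$ such that the functions $t_i=\chi_{w_i}$ are algebraically independent, and put $\ell=\max_i\|w_i\|$.

As in \cite[Section 5]{KKT}, we compute with the two elementary matrices
\[
U(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad V(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}.
\]
Every matrix of $\mathrm{SL}_2(\C)$ with nonzero lower left entry has the form
\begin{equation}\label{eq:UVU}
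U(a)V(b)U(c)=\begin{pmatrix}1+ab&a+c+abc\\b&1+bc\end{pmatrix}.
\end{equation}
Hence the substitution $\rho(x_i)=U(a_i)V(b_i)U(c_i)$ embeds $\T$ in the polynomial ring in the variables $a_i,b_i,c_i$. We write $\deg$ for the total degree in that ring.

\begin{lem}\label{lem:degree}
For every $w\in F_N$ we have $\deg\chi_w=2\|w\|$.
\end{lem}

\begin{proof}
Let $w$ be cyclically reduced of length $k\ge1$. Merging adjacent factors $U$ in cyclic order, we get $\chi_w=\mathrm{tr}\prod_{r=1}^kU(u_r)V(v_r)$, where each $v_r$ is some $\pm b_i$. The junctions $x_ix_j$, $x_ix_j^{-1}$, $x_i^{-1}x_j$ and $x_i^{-1}x_j^{-1}$ give
\[
u_r=c_i+a_j,\qquad c_i-c_j,\qquad a_j-a_i,\qquad -a_i-c_j
\]
respectively. None of these vanishes, because $w$ is cyclically reduced. The part of degree $2k$ of the trace is therefore $\prod_ru_rv_r\neq0$.
\end{proof}

For real $m\ge0$, let $\T_m$ be the span of $1$ and the products $\chi_{v_1}\cdots\chi_{v_k}$ with $\sum_i\|v_i\|\le m$.

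\begin{lem}\label{lem:dim}
We have $\dim\T_m\le(2m+1)^d$.
\end{lem}

\begin{proof}
Consider the representations with $\rho(x_1)=\mathrm{diag}(u,u^{-1})$ and $\rho(x_i)=U(a_i)V(b_i)U(c_i)$ for $i\ge2$, where $a_2=1$. They depend on $3N-3=d$ parameters. Their conjugates are dense, since a generic $\rho(x_1)$ is diagonalizable and a further diagonal conjugation rescales $a_2$. So restriction to this family is injective on $\T$. By (\ref{eq:UVU}), an element of $\T_m$ restricts to a Laurent polynomial in which every exponent of every parameter lies in $[-m,m]$.
\end{proof}

\subsection{Algebraic relations}

Let $t_1,\dots,t_d$ be algebraically independent elements of a commutative $\C$-algebra without zero divisors, where $d\ge1$ is arbitrary in this subsection. Let $f$ be an element which is algebraic over $\C(t_1,\dots,t_d)$. The polynomials in $\C[y,z_1,\dots,z_d]$ vanishing at $(f,t_1,\dots,t_d)$ are the multiples of one irreducible polynomial $P$. Let $\delta(f)$ be the total degree of $P$ in $z_1,\dots,z_d$.

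\begin{lem}\label{lem:relation}
For integers $J\ge0$ and $D\ge\delta=\delta(f)$, the elements $f^jt_1^{i_1}\cdots t_d^{i_d}$ with $j\le J$ and $i_1+\dots+i_d\le D$ span a space of dimension at least
\[
(J+1)\left(\binom{D+d}{d}-\binom{D-\delta+d}{d}\right).
\]
As $D\to\infty$, the second factor is $\big(\delta/(d-1)!+o(1)\big)D^{d-1}$.
\end{lem}

\begin{proof}
The polynomials of degree at most $J$ in $y$ and at most $D$ in $z$ form a space of dimension $(J+1)\binom{D+d}{d}$. Any of them that vanishes at $(f,t)$ equals $PQ$, where $Q$ has degree at most $J$ in $y$ and at most $D-\delta$ in $z$.
\end{proof}

\section{Theory for entropy vs inverse entropy}

\subsection{Linear inequalities through a volume}

For $\phi\in\Out(F_N)$ and $s>0$, we define
\[
\vol_\phi(s)=\limsup_{m\to\infty}\frac{\dim\big(\T_m\cdot\phi(\T_{sm})\big)}{m^d}.
\]
Here $d=3N-3$, the parameter $m$ is real, and the product of two subspaces means the span of the products of their elements. Applying $\phi^{-1}$ to this subspace and replacing $m$ with $m/s$, we obtain the symmetry
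\begin{equation}\label{eq:symmetry}
\vol_{\phi}(s)=s^d\,\vol_{\phi^{-1}}(1/s).
\end{equation}
In particular $\phi$ and $\phi^{-1}$ have the same volume at $s=1$. The following is our substitute for (\ref{eq:KKT}). It bounds $\log\vol_\phi(1)$ on both sides by affine functions of $\log L(\phi)$.

\begin{thm}\label{thm:volume}
For every $\phi\in\Out(F_N)$ and every $s>0$, we have
\[
\frac{s\,L(\phi)}{(d-1)!\,\ell^d}\le\vol_\phi(s)\le2^d\big(1+sL(\phi)\big)^d.
\]
\end{thm}

\begin{proof}
Since $\phi(\T_{sm})\subset\T_{sL(\phi)m}$, the right inequality follows from Lemma \ref{lem:dim}.

For the left one, take $w\ne1$ and put $f=\chi_{\phi(w)}$. This function is algebraic over $\C(t_1,\dots,t_d)$. Write its irreducible relation as
\[
p_r(t)f^r+p_{r-1}(t)f^{r-1}+\dots+p_0(t)=0,\qquad p_r\ne0,
\]
where every $p_j$ has degree at most $\delta=\delta(f)$. The $t_i$ are algebraically independent, so $p_r(t)\neq0$ and $r\ge1$. By Lemma \ref{lem:degree} we have $\deg p_j(t)\le2\ell\delta$. Hence
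\[
r\deg f\le\deg\big(p_r(t)f^r\big)\le2\ell\delta+(r-1)\deg f.
\]
Using Lemma \ref{lem:degree} again, we get $\|\phi(w)\|\le\ell\delta$.

Now let $J=\lfloor sm/\|w\|\rfloor$ and $D=\lfloor m/\ell\rfloor$. The monomials of Lemma \ref{lem:relation} all lie in $\T_m\cdot\phi(\T_{sm})$. Letting $m\to\infty$, we find
\[
\vol_\phi(s)\ge\frac{s}{\|w\|}\cdot\frac{\delta}{(d-1)!\,\ell^{d-1}}\ge\frac{s}{(d-1)!\,\ell^d}\cdot\frac{\|\phi(w)\|}{\|w\|}.
\]
It remains to take the supremum over $w$.
\end{proof}

\begin{thm}\label{thm:upper}
There is a constant $K=K(N)$ such that every $\phi\in\Out(F_N)$ satisfies
\[
L(\phi^{-1})\le K\,L(\phi)^{3N-4}\qquad\mbox{and}\qquad\ent(\phi^{-1})\le(3N-4)\,\ent(\phi).
\]
In particular $C_N\le3N-4$.
\end{thm}

\begin{proof}
Put $n=L(\phi)$. By Theorem \ref{thm:volume} and (\ref{eq:symmetry}),
\[
\frac{n\,L(\phi^{-1})}{(d-1)!\,\ell^d}\le\vol_{\phi^{-1}}(n)=n^d\,\vol_\phi(1/n)\le4^dn^d.
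\]
This is the first inequality, with $K=(4\ell)^d(d-1)!$. For the second, apply the first to $\phi^k$, take $k$-th roots and let $k\to\infty$.
\end{proof}

\subsection{Linear inequalities for special groups}

Let $G$ be a group with a finite symmetric generating set $S$ and word length $|\cdot|$. Put $|\alpha|=\max_{x\in S}|\alpha(x)|$ for $\alpha\in\Aut(G)$. For $\phi\in\Out(G)$, let $|\phi|$ be the minimum over its representatives, and put $\ent(\phi)=\lim_k\frac1k\log|\phi^k|$. For free groups this agrees with the earlier definition, because $|\phi|$ and $L(\phi)$ are comparable \cite{FM,LSV}.

We assume that a finite index subgroup of $G$ has a quasi-isometric homomorphic embedding in a finitely generated right-angled Coxeter group. Every virtually compact special group has this property \cite{HW,DJ}. Growth of automorphisms of such groups is studied by Fioravanti \cite{Fioravanti}.

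\begin{thm}\label{thm:special}
For such a group $G$ there are constants $K$ and $e$ such that
\[
|\alpha^{-1}|\le K|\alpha|^e\qquad\mbox{for every }\alpha\in\Aut(G).
\]
Consequently $\ent(\phi^{-1})\le e\cdot\ent(\phi)$ for every $\phi\in\Out(G)$.
\end{thm}

We first need a replacement for Lemma \ref{lem:degree}. It is supplied by the Tits representation with a variable parameter. The degree of a polynomial matrix means the largest degree of an entry.

\begin{lem}\label{lem:tits}
There are a representation $\rho_0:G\to\mathrm{GL}_m(\C[u])$ and a constant $c>0$ such that $\deg\rho_0(g)\ge c|g|-c^{-1}$ for all $g\in G$.
\end{lem}

\begin{proof}
The property passes to quasi-isometrically embedded subgroups by restriction, and to finite index overgroups by induction of representations. So we may assume that $G$ is a right-angled Coxeter group with generators $r_1,\dots,r_m$. After taking a free product with $\mathbb Z/2$, we may also assume that no generator is central. Let $E_i\neq\emptyset$ be the set of $j$ such that $r_j$ does not commute with $r_i$. We let $r_i$ act on $\C[u]^m$ by changing only the $i$-th coordinate:
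\[
v_i\ \longmapsto\ -v_i+u\sum_{j\in E_i}v_j.
\]
These maps are involutions and satisfy the commutation relations.

Apply the letters of a geodesic word one at a time to $(1,\dots,1)$. We claim that all leading coefficients stay positive, and that applying $r_i$ strictly raises $\deg v_i$, to the value $1+\max_{j\in E_i}\deg v_j$. By induction, it suffices to check that $\deg v_j\ge\deg v_i$ for some $j\in E_i$ just before $r_i$ is applied. If $r_i$ has not yet been used, then $\deg v_i=0$. Otherwise, since the word is geodesic, some $r_j$ with $j\in E_i$ has been used after the last $r_i$. That step made $\deg v_j>\deg v_i$, and degrees never drop. This proves the claim.

After $k$ letters the sum of the degrees is at least $k$. So the matrix of the word has degree at least $k/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
We may assume that $G$ is infinite. The set $R=\mathrm{Hom}(G,\mathrm{GL}_m(\C))$ is an affine algebraic set, whose coordinates are the entries of $\rho(x)$ for $x\in S$. The specializations of $\rho_0$ form a nonconstant irreducible curve in $R$. Let $Z$ be an irreducible component containing this curve. In this proof $d\ge1$ denotes $\dim Z$.

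There is a constant $\kappa$ such that, on each of the finitely many $d$-dimensional components of $R$, the polynomial functions of degree at most $k$ form a space of dimension at most $\kappa k^d$ for all $k\ge1$. By Noether normalization, there are algebraically independent functions $t_1,\dots,t_d$ of degree one on $Z$ such that $\C[Z]$ is integral over $\C[t_1,\dots,t_d]$.

Let $n=|\alpha|$ and $x\in S$, and let $f\in\C[Z]$ be an entry of $\rho(\alpha^{-1}(x))$. The map $\rho\mapsto\rho\circ\alpha^{-1}$ carries $Z$ isomorphically to a component $Z'$. On $Z'$ the function $f$ becomes a coordinate, and each $t_i$ becomes a polynomial of degree at most $n$. Lemma \ref{lem:relation}, with $J=nD$ and $D\to\infty$, therefore gives
\[
\frac{n\,\delta(f)}{(d-1)!}\le\kappa\,(2n)^d.
\]
Thus $\delta(f)\le K_1n^{d-1}$, where $K_1$ does not depend on $\alpha$.

Since $f$ is integral over the polynomial ring $\C[t_1,\dots,t_d]$, its irreducible relation is monic in $f$. Evaluate this relation at $\rho_0$. The polynomial $f(\rho_0)\in\C[u]$ then satisfies a monic equation whose coefficients have degree at most $K_2n^{d-1}$, with $K_2$ independent of $\alpha$. So its own degree is at most $K_2n^{d-1}$. This holds for all entries, and Lemma \ref{lem:tits} gives $|\alpha^{-1}(x)|\le Kn^{d-1}$.

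For the last assertion, apply this bound to a shortest representative of $\phi^k$ and let $k\to\infty$.
\end{proof}

\section{Examples and Observations}

\subsection{Examples}

From now on $N\ge3$. For an integer $n\ge1$, define endomorphisms $\sigma$ and $\tau$ of $F_N$ recursively by $\sigma(x_1)=\tau(x_1)=x_1$ and
\begin{align*}
\sigma(x_j)&=x_j\,\sigma(x_{j-1})^n &&(2\le j\le N),\\
\tau(x_2)&=x_N^{-n}\,x_2\,x_N^{n},\\
\tau(x_j)&=\big(x_1\tau(x_{j-1})\big)^{-n}\,x_j\,\big(x_1\tau(x_{j-1})\big)^{n} &&(3\le j\le N).
\end{align*}
Each of them involves $N-1$ nested $n$-th powers of twists. Those of $\sigma$ are visible in homology, and those of $\tau$ are not.

We also need one automorphism that does not depend on $n$. The elements
\[
y_1=x_1,\qquad y_2=x_1x_N,\qquad y_j=x_{j-1}\quad(3\le j\le N)
\]
form a basis. Define $\omega\in\Aut(F_N)$ by $\omega(y_j)=y_{j+1}$ for $j<N$ and $\omega(y_N)=y_1y_2$. Then $\omega(x_1)=x_1x_N$, and the characteristic polynomial of $\omega$ on $H_1(F_N)$ is $X^N-X-1$. We put
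\[
\psi_n=\sigma\circ\tau\circ\omega.
\]

\subsection{Observations}

The first observation is that all $2N-2$ powers can be undone at a cost linear in $n$.

\begin{lem}\label{lem:short}
The maps $\sigma$ and $\tau$ are automorphisms, and $|\psi_n^{-1}|\le22\,n\,|\omega^{-1}|$.
\end{lem}

\begin{proof}
We have $\sigma(x_jx_{j-1}^{-n})=x_j$ for $j\ge2$. Put $X_j=g_jx_jg_j^{-1}$, where
\[
g_1=1,\qquad g_j=(x_1x_{j-1})^n\quad(3\le j\le N),\qquad g_2=X_N^n=g_Nx_N^ng_N^{-1}.
\]
For $j\ne2$ the definition of $\tau$ gives $\tau(X_j)=x_j$. It follows that $\tau(X_2)=x_N^n\tau(x_2)x_N^{-n}=x_2$. So $\sigma$ and $\tau$ are surjective, and hence are automorphisms.

The automorphism $\tau^{-1}\circ\sigma^{-1}$ fixes $x_1$. For $j\ge2$ it sends $x_j$ to
\[
X_jX_{j-1}^{-n}=g_j\,x_j\,g_j^{-1}\cdot g_{j-1}\,x_{j-1}^{-n}\,g_{j-1}^{-1}.
\]
Every $g_j$ has length at most $5n$, so this word has length at most $21n+1\le22n$.
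\end{proof}

The second is that no cancellation occurs in the definitions of $\sigma$ and $\tau$.

\begin{lem}\label{lem:words}
Put $z=x_1x_N$.
\begin{itemize}
\item[(1)] The word $\sigma(x_N)$ is positive, has length $|\sigma|$, and contains $n^{N-2}$ disjoint subwords $x_1^n$.
\item[(2)] The word $\tau(z)$ is cyclically reduced, has length greater than $|\tau|$, and contains $2(2n)^{N-2}$ disjoint subwords $x_N^{\pm n}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) All the words $\sigma(x_j)$ are positive. We have $\sigma(x_2)=x_2x_1^n$, and $\sigma(x_j)$ contains $n$ disjoint copies of $\sigma(x_{j-1})$.

(2) By induction on $j\ge2$, the word defining $\tau(x_j)$ is reduced, begins with $x_N^{-1}$ and ends with $x_N$. Indeed, this is clear for $j=2$, and at each new junction one letter is $x_1^{\pm1}$ and the other is $x_N^{\pm1}$ or $x_j$. Hence $\tau(z)=x_1\tau(x_N)$ is cyclically reduced. The word $\tau(x_2)$ contains two disjoint subwords $x_N^{\pm n}$. For $j\geq3$, the word $\tau(x_j)$ contains $2n$ disjoint copies of $\tau(x_{j-1})^{\pm1}$. This gives the count, and shows that $|\tau|=|\tau(x_N)|$.
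\end{proof}

The third is that a congruence condition guarantees full irreducibility.

\begin{lem}\label{lem:irreducible}
There is an integer $q\ge1$ such that $\psi_n$ is fully irreducible whenever $q$ divides $n$.
\end{lem}

\begin{proof}
The Galois group of $X^N-X-1$ over $\Q$ is the full symmetric group \cite{Osada}. By the Frobenius density theorem there is a prime $p_1$ modulo which this polynomial is irreducible. There is also a prime $p_2$ modulo which it is the product of a linear factor and an irreducible factor of degree $N-1$. Let $q=p_1p_2$, and suppose that $q$ divides $n$.

On $H_1(F_N)$, the map $\tau$ is the identity and $\sigma$ is the identity modulo $n$. So the characteristic polynomial of $\psi_n$ is congruent to $X^N-X-1$ modulo $q$. It is therefore irreducible, and its Galois group contains an $(N-1)$-cycle. This group is doubly transitive, hence primitive, and it is nonabelian because $N\ge3$.

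Let $\xi$ be a root and $k\ge1$. By primitivity, $\Q(\xi^k)$ is either $\Q$ or $\Q(\xi)$. In the first case the unit $\xi^k$ equals $\pm1$, so $\xi$ is a root of unity and the Galois group is abelian, a contradiction. Thus $\xi^k$ has degree $N$, and $\psi_n^k$ preserves no nonzero proper subspace of $H_1(F_N;\Q)$. A nontrivial proper free factor with invariant conjugacy class would span such a subspace.
\end{proof}

\section{A lower bound of $C_N$}

Let $\phi_n\in\Out(F_N)$ be the class of $\psi_n^{-1}$.

\begin{thm}\label{thm:lower}
Let $N\ge3$. There are constants $c,C>0$ such that, for every sufficiently large multiple $n$ of $q$, the element $\phi_n$ is fully irreducible and
\[
\lambda(\phi_n)\le L(\phi_n)\le Cn,\qquad L(\phi_n^{-1})\ge\lambda(\phi_n^{-1})\ge c\,n^{2N-2}.
\]
In particular $C_N\ge2N-2$.
\end{thm}

\begin{proof}
Full irreducibility and the upper estimate follow from Lemmas \ref{lem:irreducible} and \ref{lem:short}.

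Put $r=2N|\omega|+4N+1$, which does not depend on $n$, and assume that $n\ge r$. For a cyclic word $w$, let $B(w)$ be the largest number of disjoint subwords $x_1^{\pm r}$ in $w$. We follow these blocks through $\omega$, $\tau$ and $\sigma$.

Since $\omega(x_1)=z$ has length $2$, we can apply Lemma \ref{lem:BCC} with $h=N|\omega|$. It shows that $\omega(w)$ contains $B(w)$ disjoint subwords $z^{\pm(4N+1)}$.

By Lemma \ref{lem:words} (2), we can apply Lemma \ref{lem:BCC} to $\tau$ and $v=z$ with $h=2N$. Hence $\tau\omega(w)$ contains $B(w)$ disjoint subwords $\tau(z)^{\pm1}$. It therefore contains $2(2n)^{N-2}B(w)$ disjoint subwords $x_N^{\pm n}$.

By Lemma \ref{lem:words} (1), we can apply Lemma \ref{lem:BCC} to $\sigma$ and $v=x_N$ with $h=2N$. Each of the subwords $x_N^{\pm n}$ then yields a subword $\sigma(x_N)^{\pm(n-4N)}$ of $\psi_n(w)$, and these are disjoint. Each of them contains $(n-4N)\,n^{N-2}\lfloor n/r\rfloor$ disjoint subwords $x_1^{\pm r}$.

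Altogether we have $B(\psi_n(w))\ge M_nB(w)$, where
\[
M_n=2(2n)^{N-2}\,(n-4N)\,n^{N-2}\lfloor n/r\rfloor.
\]
Starting from $w=x_1^r$, we obtain $\|\psi_n^k(w)\|\ge M_n^k$ for all $k$. Thus $\lambda(\phi_n^{-1})\ge M_n\ge c\,n^{2N-2}$ for large $n$. Finally,
\[
C_N\ge\frac{\ent(\phi_n^{-1})}{\ent(\phi_n)}\ge\frac{(2N-2)\log n+\log c}{\log n+\log C},
\]
and the right side tends to $2N-2$ as $n\to\infty$.
\end{proof}

Theorems \ref{thm:upper} and \ref{thm:lower} together prove (\ref{eq:main}). They also determine the order of the multiplicative constant in the asymmetry theorem of \cite{AB}. Recall that Outer space consists of marked metric graphs $X$ of rank $N$ and volume one. It carries the asymmetric distance $\dist(X,Y)=\log\sup_{w\ne1}\ell_Y(w)/\ell_X(w)$, where $\ell_X(w)$ is the length of the immersed loop representing $w$ \cite{FM}. A point is {\it $\varepsilon$-thick} if all its essential loops have length at least $\varepsilon$.

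\begin{cor}\label{cor:outer}
Let $N\ge3$ and $0<\varepsilon\le1/N$. There is a constant $A=A(N,\varepsilon)$ such that
\[
\dist(Y,X)\le(3N-4)\,\dist(X,Y)+A
\]
for all $\varepsilon$-thick points $X$ and $Y$. No such inequality holds with a coefficient less than $2N-2$.
\end{cor}

\begin{proof}
Let $R_\phi$ be the marked rose with $\ell_{R_\phi}(w)=\|\phi(w)\|/N$. It is $\varepsilon$-thick, and $\dist(R_\phi,R_\psi)=\log L(\psi\phi^{-1})$. The thick part is cocompact, so each of its points lies within a bounded distance of some $R_\phi$ in both directions. The two assertions now follow from Theorems \ref{thm:upper} and \ref{thm:lower}.
\end{proof}

A gap of $N-2$ remains in (\ref{eq:main}). We have not found a way to nest more than $2N-2$ powers while keeping the inverse linear in $n$, and we expect that the examples above are extremal.

\begin{conj}
For every $N\ge3$ we have $C_N=2N-2$.
\end{conj}

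\end{document}
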